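# Berry's random wave conjecture for almost every smooth metric of negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We multiply the metric of a compact negatively curved manifold, of any dimension $d\ge2$, by a Gaussian conformal factor of class $C^\infty$. We prove that, almost surely, the full sequence of Laplace eigenfunctions, rescaled to the wavelength around a uniformly chosen point, converges in law to the Berry Gaussian field. The eigenfunctions are also $O(\lambda^\varepsilon)$ in sup norm. The same conclusions hold with probability $1-O(h^\infty)$ for $-\frac{h^2}{2}\Delta+h^\alpha q_\omega$, with $\alpha$ near $1$, where the Gaussian potential $q_\omega$ decorrelates at scale $h^\beta$ and $\beta>0$ is arbitrarily small. The proof follows the covariance of the noise from the Ehrenfest scale down to the mean level spacing.

## 1. Introduction

**Background.** Berry [Be] predicted that the high-energy eigenfunctions of a classically chaotic system look locally like Gaussian superpositions of plane waves. Abert, Bergeron and Le Masson [ABL] and Ingremeau [In] made this precise: an eigenfunction observed at the scale of its wavelength, around a random point, should converge in law to the isotropic monochromatic Gaussian field. This is stronger than the quantum unique ergodicity conjecture of Rudnick and Sarnak [RS]. What is known for a general negatively curved metric is much weaker. Semiclassical measures have positive entropy [An, AN], and full support on surfaces [DJN], while the trivial sup-norm bound has been improved only by a logarithmic factor [Bé]. See [No] for a survey.

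**The setting: smooth noise.** Ingremeau and Vogel [IV1] proposed to add to the Laplacian a small noise, smooth at a scale $h^\beta$ much larger than the wavelength $h$. Following [IR], they obtained the Gaussian limit for Lagrangian states propagated during a time $o(|\log h|)$, and left the eigenfunctions open. Later work on this model concerns a conjugate of the Laplacian [IV2], and spectral statistics at the scale $h/|\log h|$ [Mo].

There are two obstacles on the way to the eigenfunctions. They are only resolved at the Heisenberg time $h^{1-d}$, far beyond the Ehrenfest time. Moreover, a spectral window of width $h$ contains $h^{1-d}$ of them, whereas a smooth noise supplies only $h^{-O(\beta)}$ random variables. For a random metric of class $C^\infty$ this number is $h^{-o(1)}$.

**The result: Gaussian eigenfunctions.**

*Theorem 2.3 states that Berry's conjecture holds, with no exceptional subsequence, for almost every $C^\infty$ negatively curved metric in a conformal class, in every dimension.*

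*Theorem 2.4, from which it follows, is the corresponding statement for a semiclassical operator with smooth noise. It covers Gaussian potentials of the type introduced in [IV1] (Corollary 2.5).*

To our knowledge, the conclusion of Theorem 2.3 has not appeared in the literature for any negatively curved metric. Gaussian limits, possibly with loss of mass, were proved for random regular graphs in [BS]. Chatterjee and Galkowski [CG] obtain quantum unique ergodicity after a nonlocal perturbation which rotates neighbouring eigenfunctions, and we use such rotations in Section 7. Delocalization for the weakly disordered Anderson model, which has one random variable per site, is studied in [BDH, OA, YY].

The Brownian flow with a moving spectral parameter that we use comes from random matrix theory [SW], and its use on successive scales appears in [OA, YY]. We also borrow the notion of a quantum expander [Ha], the principle that small crossings imply freeness [BBH], and the hyperbolic dispersion estimate of [An, AN]. Section 5.3 is a quantitative Hopf argument, related to the irreducibility of boundary representations [BM].

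## 2. Main results

Throughout, $(X,g_0)$ is a smooth compact connected manifold without boundary, of dimension $d\ge2$ and negative sectional curvature.

### 2.1. Local weak limits

Let $\mathcal U\subset X$ be open and equipped with an orthonormal frame, which identifies $T_xX$ with $\mathbb R^d$. The *Berry Gaussian field* is the real centred Gaussian field on $\mathbb R^d$ with covariance $\int_{\mathbb S^{d-1}}e^{i(y-y')\cdot\xi}d\xi$, where $d\xi$ has mass one. It is the *local weak limit* of a family $\psi_h$ if, for every $\mathcal U$ and every frame, with $x$ uniform in $\mathcal U$, the function $y\mapsto\psi_h(\exp_x(hy))$ converges to it in law in $C^\infty(\mathbb R^d)$.

If $\chi$ is a real function in $C_c^\infty(\mathbb R^d)$, or the Dirac mass at $0$, let $v_x$ be the image of the measure $\chi$ under $y\mapsto\exp_x(hy)$. We put $\mathsf v(\chi)=\int_{\mathbb S^{d-1}}|\hat\chi|^2d\xi$.

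### 2.2. The noisy operator

The constant $\beta_0>0$ below is small and depends only on $d$.

**Hypothesis 2.1** (the metric). We have $g=e^{2\varphi}g_0$, where $\varphi$ may depend on $h$. The sectional curvature of $g$ is at most $-1/A_0$, and $\|\varphi\|_{C^k}\le A_kh^{-\beta_0\max(k-10,0)}$ for all $k$.

Fix a radial, nonincreasing $\chi_0\ge0$ in $C_c^\infty(\mathbb R^d)$. Normalize it so that $\phi=\chi_0*\chi_0$, as a function of the radius, satisfies $\int_0^\infty\phi=1$.

**Hypothesis 2.2** (the noise). Let $0<\beta\le\beta_0$, $\ell\asymp h^\beta$, and $h^{-\beta_1}\le\sigma\lesssim h^{-\beta_0}$ with $\beta_1>0$. Partition $X$ into $K$ sets $X_j\ni x_j$ of diameter $O(\ell^2)$ and volume $\asymp\ell^{2d}$. With numbers $\kappa_j=e^{\varphi(x_j)}+O(\ell)$, set
$$q_j(x)=\ell^{-\frac{d+1}2}\big(\kappa_j^d\,\mathrm{Vol}_{g_0}X_j\big)^{\frac12}\chi_0\big(\kappa_j\,\mathrm{dist}_{g_0}(x,x_j)/\ell\big).$$
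The vector $\omega\in\mathbb R^K$ is standard Gaussian. Finally, $\mathcal R_\omega$ is a real potential. For $|\omega|\le K$, it and its first two $\omega$-derivatives have $C^k$ norms $O(h^{1/2-k/10})$.

The covariance of the noise is a Riemann sum:
$$\mathcal C(x,y):=\sum_jq_j(x)q_j(y)=\ell^{-1}\phi\big(\mathrm{dist}_g(x,y)/\ell\big)+O(1)\mathbf 1_{\mathrm{dist}(x,y)\le C\ell}.\tag{2.1}$$
We consider
$$H_\omega=\frac1{2h}(-h^2\Delta_g-1)+\sigma\sum_j\omega_jq_j+\mathcal R_\omega .\tag{2.2}$$

### 2.3. The main results

Let $(e_k)$ be a real orthonormal basis with $-\Delta_{g_0}e_k=\lambda_k^2e_k$, and let $(\xi_k)$ be independent standard Gaussian variables.

**Theorem 2.3.** *There is a function $s(\lambda)\to\infty$, depending only on $(X,g_0)$, with the following property. Let*
$$g=e^{2\varphi}g_0,\qquad\varphi=\sum_kc_k\xi_ke_k,$$
*where $c_k$ decays faster than any power of $k$ and $c_k\ge c(1+\lambda_k)^{-s(\lambda_k)}$ for some $c>0$. Almost surely on the event that $g$ has negative curvature, every sequence of real functions with*
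$$-\Delta_g\psi=h^{-2}\psi,\qquad\|\psi\|_{L^2}^2=\mathrm{Vol}_gX,\qquad h\to0,$$
*has the Berry Gaussian field as its local weak limit. It also satisfies $\|\psi\|_\infty=O(h^{-\varepsilon})$ for every $\varepsilon>0$.*

The law of $\varphi$ has full support in $C^\infty(X)$. If $c_k=c(1+\lambda_k)^{-s(\lambda_k)}$ with $c$ small, then $g$ is negatively curved with probability close to one.

**Theorem 2.4.** *Assume Hypotheses 2.1 and 2.2. Fix $\varepsilon>0$, a real $\chi\in C_c^\infty(\mathbb R^d)$, and $\mathcal U$ with its frame. With probability $1-O(h^\infty)$, every real $\psi$ with $\|\psi\|^2=\mathrm{Vol}\,X$ and $\|H_\omega\psi\|\le h^{2d^2}$ satisfies*
$$\Big|\int_{\mathcal U}\big(e^{i\langle\psi,v_x\rangle}-e^{-\mathsf v(\chi)/2}\big)dx\Big|\le\varepsilon,\tag{2.3}$$
*and is within $O(h^{2d^2})$ in $L^2$ of a function bounded by $h^{-\varepsilon}$. The estimates are uniform over all data satisfying the hypotheses with given constants.*

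**Corollary 2.5.** *Let $g=g_0$, $0<\beta\le\beta_0$, $1-\beta_0\le\alpha<1-\beta/2$ and $q_\omega=\ell^{1/2}\sum_j\omega_jq_j$. With probability $1-O(h^\infty)$, all real eigenfunctions of $-\frac{h^2}2\Delta+h^\alpha q_\omega$ with eigenvalue $E\in[\frac14,1]$, normalized as above, satisfy $\|\psi\|_\infty\le h^{-\varepsilon}$ and (2.3) at the wavelength $h/\sqrt{2E}$.*

**Remark 2.6.** The bound $\alpha<1-\beta/2$ is the condition $\beta<2-2\alpha$ of [IV1]. We treat only Gaussian noise, with $(\alpha,\beta)$ near $(1,0)$, and the function $s$ is not explicit. We prove nothing about an individual metric. The sup-norm bound is in fact false on some hyperbolic three-manifolds [RS].

### 2.4. Ideas of the proof and organization of the paper

We split the noise into a bounded number of independent pieces of decreasing size. At each stage we compress the $q_j$ to the spectral window that the next piece will mix, and we study their covariance there.

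The first piece randomizes the phases along geodesics. Sections 3 and 4 show that it prevents waves from refocusing, up to a small polynomial time. Section 5 deduces that the compressed $q_j$ have small crossings and that their covariance has a spectral gap.

Section 6 contains no geometry. It shows that the gap improves to a quantum expander bound, and that these properties pass from one window to a polynomially smaller one with no polynomial loss. The expander bound is what replaces a large number of random variables. In the last window the covariance is that of the Gaussian orthogonal ensemble (GOE), and Section 7 concludes by rotation invariance. Section 8 assembles the proofs.

### 2.5. Notations and conventions

We write $\|\cdot\|$ for operator and Hilbert space norms, and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. An event is *overwhelming* if its probability is $1-O(h^\infty)$. For nonnegative numbers or operators, $A\prec B$ means that $A\le h^{-a}B$ is overwhelming for every $a>0$. Our quantities depend on continuous parameters with Lipschitz or Hölder constants $h^{-C}$, so by a net such bounds hold for all values of the parameters at once.

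We use the matrix martingale inequality of [BGM] in the following form. If the $B_j$ are independent Brownian motions and the $Y_j$ are adapted matrices of size at most $h^{-C}$, then
$$\int_0^1\Big(\big\|\sum_jY_jY_j^*\big\|+\big\|\sum_jY_j^*Y_j\big\|\Big)ds\prec M^2\ \Longrightarrow\ \sup_{s\le1}\Big\|\int_0^s\sum_jY_j\,dB_j\Big\|\prec M.\tag{2.4}$$

All coefficients and cut-offs lose at most $h^{-C\beta_0}$ per derivative. The semiclassical calculus, Gårding's inequality and Egorov's theorem for bounded times therefore apply [Zw], with errors $O(h^{1/2})$. The geodesic flow is $\Phi^t$. A tilde denotes the lift to the universal cover, whose deck group is $\Gamma$. After a constant rescaling, the injectivity radius exceeds $1000$.

## 3. WKB states on the universal cover

In Sections 3 to 5 we take $\mathcal R_\omega=0$. We write $H=H_\omega$, $V=\sigma\sum\omega_jq_j$ and $U_t=e^{-itH}$. Semiclassical estimates are made on the overwhelming event $|\omega|\le K$. Put
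$$N=\pi(2\pi)^{-d}|\mathbb S^{d-1}|\,\mathrm{Vol}(X)\,h^{1-d},$$
so that $N/\pi$ is the mean density of states of $H$. For $|k|\le1/(4h)$ and a ball $B$ of radius $\varrho\ge\ell$, the local Weyl law and Egorov's theorem give
$$\mathbf 1_{[k,k+1]}(H)(x,x)\lesssim N,\qquad\|\mathbf 1_B\mathbf 1_{[k,k+1]}(H)\|^2\lesssim\varrho.\tag{3.1}$$

Let $T=h^{-\beta_2}$, where $\beta_2\ll\beta$ is chosen in Section 4. Let $\Xi$ be a smooth cut-off in $H/T$, equal to one near $0$. Changing it by $O(h^\infty)$, we may assume that it is an integral of the $U_t$ over $|t|\le1/10$.

On $\tilde X$, let $\Theta(x,y)$ be the volume density in polar coordinates about $x$, and put
$$\mathsf e(x,y)=\Theta(x,y)^{-1/2}\exp\Big(\frac ih\mathrm{dist}(x,y)-i\int_{[x,y]}V\Big).$$
This is symmetric in $x$ and $y$. Fix $x$, write $r=\mathrm{dist}(x,\cdot)$, and let $\pi_t$ move a point by $t$ towards $x$. This map preserves $\Theta^{-1}dy$ and contracts the spheres by $e^{-ct}$.

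In this section all distances lie between $1/5$ and $A|\log h|$, and all times between $0$ and $A|\log h|$, with $A$ arbitrary. In this range, the derivatives of order $k\ge1$ of $r$, $\log\Theta$, $\pi_t$ and $\int V$ are $O(h^{-C\beta_0k})$, with $C$ independent of $A$. Indeed, the shape operator of the spheres solves the Riccati equation and lies between two positive constants. Each of its tangential derivatives thus solves a linear equation along the rays with contracting homogeneous part, whose source involves only lower derivatives and the curvature.

We call $b$ a *symbol of size $M$* if $|\nabla^kb|\le C_kMh^{-k/10}$ for all $k$.

**Lemma 3.1.** *The following hold up to $O(Mh^\infty)$.*

1. *If $b$ is a symbol of size $M$, then $\tilde U_t(\mathsf e\,b)=\mathsf e\,b_t$ with $b_t\sim\sum_jh^j(L_jb)\circ\pi_t$. Here $L_0=1$, and $L_j$ is a differential operator of order $2j$ whose coefficients are symbols of size $h^{-j/5}$.*
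2. *If $f$ is a symbol of size $M$ supported in $[\frac15,A|\log h|]$, the kernel of $\int f(t)\tilde U_tdt$ is $c_dh^{-\frac{d-1}2}\mathsf e\,(f(r)+b)$. Here $b$ is a symbol of size $Mh^{1/2}$, supported where $r\in\operatorname{supp}f$.*
3. *A pseudodifferential cut-off acts locally on the amplitude. To leading order it multiplies it by the value of its symbol at $(y,dr)$.*

*Derivatives of the amplitudes in $\omega$ obey the same bounds.*

*Proof.* With $\mathsf a=e^{-ir/h}\mathsf e$, the Schrödinger equation for $\mathsf e\,b_t$ reads
$$(\partial_t+\partial_r)b_t=\tfrac{ih}2\mathsf a^{-1}\Delta(\mathsf ab_t).$$
Solve it by iteration, using the derivative bounds above, and estimate the remainder by Duhamel's formula and unitarity. This gives (1), and each term is a polynomial in $V$. For bounded times (2) is the usual parametrix. The general case follows from (1) by a partition of unity in $t$. Statement (3) is stationary phase. ∎

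Fix $T_0\asymp|\log h|$ with $e^{-cT_0}\le h^{2d+2}$.

**Lemma 3.2.** *Let $u$ be supported in a ball $B(o,3)\subset\tilde X$, with $\|u\|=1$. Then $\tilde\Xi\tilde U_{T_0}u=\mathsf e(o,\cdot)b+O(h^\infty)$, where $b$ is a symbol of size $h^{-d}$ supported in $|r-T_0|\le4$. Moreover $\|\Theta^{-1/2}\nabla^kb\|\lesssim h^{-k/9}$, and*
$$\tilde\Xi\tilde U_{T_0+t}u=\mathsf e(o,\cdot)\,b\circ\pi_t+O_{L^2}(h^{1/2}).\tag{3.2}$$

*Proof.* For $x\in B(o,3)$, the gradient of $\mathrm{dist}(x,\cdot)-\mathrm{dist}(o,\cdot)$ is $O(e^{-cT_0})$ on this shell. By interpolation, its higher derivatives are $O(h^{1-C\beta_0k})$. Hence $\mathsf e(x,\cdot)/\mathsf e(o,\cdot)$ is a symbol of size $O(1)$, and Lemma 3.1(2) gives the first claim.

Unitarity gives $\|\Theta^{-1/2}b\|\lesssim1$. Interpolating this with the symbol bounds of very high order gives the bound on $\nabla^kb$. Then (3.2) follows from Lemma 3.1(1). ∎

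Put $\mathsf U=\Xi^2U_{4T_0}$. The next lemma says that a wave is completely mixed once its homotopy class has been measured.

**Lemma 3.3.** *If $u,u'$ are supported in balls of radius $3$, then*
$$\sum_{\gamma\in\Gamma}|\langle\gamma u',\tilde{\mathsf U}u\rangle|^2\lesssim N^{-1}\|u\|^2\|u'\|^2.$$

*Proof.* Normalize $u$ and $u'$, and call the centres $o$ and $o'$. With $b$ as in Lemma 3.2 and $m$ large, put $\bar b=1+\sum_{k\le m}h^{k/9}|\nabla^kb|$ on a neighbourhood of the shell. Then $\int\bar b^2\Theta^{-1}\lesssim1$, and $\bar b$ has Lipschitz constant $O(h^{-d-1})$.

Cover $\tilde X$ by a $\Gamma$-invariant family of unit balls $B$ with bounded overlap. By the choice of $T_0$, the function $\bar b\circ\pi_{T_0}$ is comparable on $2B$ to a function of $r$ alone. Lemma 3.1(1) then gives $\tilde\Xi\tilde U_{2T_0}u=e^{ir/h}u_B$ on $B$, where, for $k$ up to any prescribed order,
$$|\nabla^ku_B|\lesssim h^{-k/4}F_B(r),\qquad\sum_B\|F_B\|_{L^2(dr)}^2\lesssim1.$$
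The same holds for $\overline{u'}$, with functions $F'_B$.

The kernel of the propagator is symmetric. Hence $\langle\gamma u',\tilde{\mathsf U}u\rangle$ is the integral of the product of these two waves, the second one translated by $\gamma$. The phase $\mathrm{dist}(o,y)+\mathrm{dist}(\gamma o',y)$ is stationary only on the segment $[o,\gamma o']$, and its transversal Hessian there is uniformly nondegenerate. Apply stationary phase on the spheres about $o$, then Cauchy–Schwarz in $r$. The integral is
$$\lesssim h^{\frac{d-1}2}\sum_B\|F_B\|\,\|F'_{\gamma^{-1}B}\|+O(h^\infty),$$
where only $O(1)$ balls occur. The pair $(B,\gamma^{-1}B)$ determines $\gamma$, and only $h^{-C}$ elements $\gamma$ matter. Square and sum. ∎

## 4. Absence of refocusing

Let $z=E+i\eta$ with $|E|\le2$ and $T^{-1/2}\le\eta\le1$. Take a smooth partition of unity $\sum_n\theta_0(t-n)=1$ with $\theta_0$ supported in $[-\frac23,\frac23]$. Then
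$$G(z)=(H-z)^{-1}=\sum_{0\le n\le T}G_n+O(h^\infty),\qquad G_n=i\int_0^\infty\theta_0(t-n)e^{itz}U_t\,dt.\tag{4.1}$$
For $n\ge1$, the operator $G_n$ is a uniformly rapidly decaying function of $H$. In particular $G_n=\Xi^mG_n+O(h^\infty)$ for each fixed $m$.

### 4.1. The noise records the trajectory

Cover $S^*X$, with bounded overlap, by *cells* $a$, which are flow boxes of length $1$ and width $\asymp\ell$. Choose operators $A_a$ microlocalized in these cells, with kernels supported in balls of radius $2$, such that $\sum A_a^*A_a=1$ microlocally near $S^*X$.

Attach three *tubes* $P$ to each cell. They are the $C_0\ell$-neighbourhoods in $X$ of the parts $[-4,-3]$, $[0,1]$ and $[3,4]$ of the geodesic through its centre, with $C_0$ large. Set
$$\mu_P=\sigma^{-1}\ell^{\frac{d+1}2}(\mathbf 1_{x_j\in P})_j\in\mathbb R^K,\qquad\text{so that }|\mu_P|\asymp\sigma^{-1}.$$

Let $\nu$ be the Fourier variable dual to $\omega$, with the convention that multiplication by $e^{-i\langle\nu_1,\omega\rangle}$ translates it by $\nu_1$. Write $\nu(P)=\langle\nu,\mu_P\rangle$. For a measure $m$ on $X$, define $\nu_m$ by $\int V\,dm=\langle\nu_m,\omega\rangle$.

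If $m\ge0$, then $\nu_m(P)\ge0$ because $q_j\ge0$. Also $\nu_m(P)$ is at most a constant times the mass of a $C\ell$-neighbourhood of $P$. Suppose that $m$ is arc length on a geodesic which passes within $C\ell$ of the cell and continues for time $5$ on both sides. Then $\nu_m(P)\ge10c_0$ for each of the three tubes, with a fixed $c_0>0$.

Take a smooth $p:\mathbb R\to[0,1]$ which vanishes on $[-c_0/2,c_0/2]$ and equals $1$ outside $[-c_0,c_0]$. With $p_i=p(\nu(P_i))$, put
$$o_a(\nu)=p_1p_2+p_1p_3+p_2p_3-2p_1p_2p_3\in[0,1].$$
We say that $\nu$ *marks* $a$ if $o_a(\nu)\ne0$. We use three facts.

**(M1)** If $|\nu_0(P)|\le c_0/4$ for all tubes and $m$ is a signed measure, then $\nu_0+\nu_m$ marks $O(\|m\|^2)$ cells. Indeed, two tubes of a marked cell carry $|m|$-mass $\gtrsim1$. A pair of points lies in two distinct tubes of only $O(1)$ cells. Now integrate against $|m|\otimes|m|$.

**(M2)** If $o_a(\nu)\neq1$ and $o_a(\nu')\ne1$, then $|\nu(P)-\nu'(P)|\le2c_0$ for one of the tubes of $a$.

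**(M3)** For $t\ge0$, multiplication by $U_t(\omega)$ translates Fourier supports only by vectors $\nu_m$, where $m\ge0$ has mass $t$. This follows from Trotter's formula.

Finally put $\tau=4T_0/L$. Here $L$ is a fixed integer so large that $\Phi^t$ and $d\Phi^t$ have Lipschitz constants at most $\ell^{-1/10}$ for $|t|\le3\tau$. The cells met by a geodesic at time intervals $\tau$ then determine its homotopy class, up to $O(1)$ choices.

**Lemma 4.1.** *For $1\le n\le A|\log h|$ we have $|G_n(x,y)|\prec N^{1/2}$.*

*Proof.* By Lemma 3.1,
$$G_n(x,y)=N^{1/2}\sum_\gamma\Theta_\gamma^{-1/2}e^{-i\langle\nu_\gamma,\omega\rangle}b_\gamma(\omega)+O(h^\infty).$$
The sum is over the geodesics from $x$ to $y$ of length $n+O(1)$. The $b_\gamma$ have bounded derivatives, and $\sum\Theta_\gamma^{-1}\lesssim1$.

Expand the moment of order $2k$, and integrate by parts in the directions $\mu_P$. Each integration gains $\sigma^{-1}$. So a term $(\gamma_i),(\gamma'_i)$ is negligible unless $\sum\nu_{\gamma_i}$ and $\sum\nu_{\gamma_i'}$ agree within $c_0$ on all tubes. In that case $\sum\nu_{\gamma_i}$ marks the cells met by each $\gamma'_i$ away from its ends. By (M1), this leaves $|\log h|^{C}$ choices of $(\gamma_i')$ for a given $(\gamma_i)$. Schur's test bounds the moment by $|\log h|^{C}N^k$. ∎

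### 4.2. Propagation between thin operators

An operator $D$ defined on $L^2(X)$ is *thin of duration $u$* if
$$\|D\Xi\|\prec T,\qquad\|D\Xi\|_2^2\prec\ell^{1/4}N,$$
and either $D=D_1$, or $D=D_1(G_n\otimes1)D_2$ with $1\le n\le u$. Here $D_1,D_2$ are independent of $\omega$ and have norm at most $h^{-C}$.

**Proposition 4.2.** *Let $u=O(|\log h|)$. There are an integer $m$ and a time $t(u)=O(|\log h|)$ such that, if $\beta_2$ is small enough, all thin operators $D,D'$ of duration $u$ satisfy*
$$\|D\,\Xi^mU_t\,D'^*\|\prec\ell^{1/20}\qquad\text{for }t(u)\le t\le2T.$$
*The same bound holds for $D(\Xi^mU_t\otimes\Xi^mU_t)D^*$ if $D$ is the column $(D_a\otimes A_a)_a$ on $L^2(X\times X)$, with the $D_a$ thin of duration $0$.*

*Proof.* **Step 1: reduction.** Call the operator $F$, and let $\Omega(\omega)$ be the square root of the Gaussian density. Consider the Hilbert–Schmidt-valued functions $f=(F^*F)^k\Omega$, for fixed $k\ge1$. It suffices to prove that
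$$\|Ff\|_{L^2(d\omega)}\le\ell^{1/9}\|f\|_{L^2(d\omega)}+O(h^\infty).\tag{4.2}$$
Indeed $\|F^*\|\prec T^2$, so iteration bounds all moments of $\|F\|$ and gives $\|F\|^2\prec T^2\ell^{1/9}$.

By (M3) and (M1), up to $O(h^\infty)$, both $f$ and $Ff$ have Fourier support where at most $\mathcal N=O(T^2)$ cells are marked. Each multiplier $o_a$ is a convolution in $\omega$ at the scale $\sigma^{-1}$, with rapidly decaying tails. Applying a bounded number of them to $f$ therefore gives a function which is negligible outside any overwhelming event. So we only need operator bounds on such events.

**Step 2: words.** For a large integer $R$, write $\Xi^mU_t=U_{t'}\mathsf U^{2R+1}$ with $t'\ge0$. Insert $\sum A_a^*A_a$ between consecutive factors $\mathsf U$, and split each of the $2R-1$ inner factors into the sheets of the cover. An inner factor is then labelled by a triple $(a,\gamma,a')$, which defines a geodesic between the centres of two cells. Record the cells met at $L+1$ equally spaced points of this geodesic, ends included.

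This gives a word $\mathbf a=(a_1,\dots,a_M)$, which determines the term $\mathsf U_{\mathbf a}$ up to $O(1)$ choices. Call the first, third, ..., last inner factors *principal*. There are $R$ of them, and they share no letters.

By Lemma 3.1, the kernel of $\mathsf U_{\mathbf a}$ is a sum of $h^{-C}$ WKB kernels, carried by geodesics which pass within $C\ell$ of all the $a_i$. We discard the words with no such geodesic. Let $J(a)\le h^{c\beta}$ be the inverse unstable Jacobian of $\Phi^\tau$ on $a$. The remaining words satisfy:

- (i) given $a_{i-1}$, there are $O(1/J(a_{i-1}))$ choices of $a_i$, since $\Phi^\tau$ is almost linear across a cell;
- (ii) given $a_{i-1}$ and $a_{i+1}$, there are $O(1)$ choices of $a_i$, by convexity of the distance;
- (iii) $\|\mathsf U_{\mathbf a}\|\lesssim h^{-C}\prod_{i<M}J(a_i)^{1/2}$, with the exponent $C$ independent of $R$, because of the factor $\Theta^{-1/2}$.

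In the term of $F$ indexed by $\mathbf a$, let $o_i$ denote the multiplier $o_{a_i}$ placed at the far left, and $o_i'$ the same multiplier placed at the far right. Consider a sum over $\mathbf a$ in which certain letters carry $o_i$, or $o_i'$, or both. By Cauchy–Schwarz and Step 1, its contribution to (4.2) is at most $C\mathcal N^M\|f\|$ times the norm of a block matrix. In this matrix the letters carrying only $o_i$ index the rows, those carrying only $o_i'$ index the columns, and those carrying both are fixed.

Let $O_k$ and $O_k'$ be the products of the $o_i$, respectively the $o_i'$, over the $k$-th principal factor. We insert the identity
$$1=\Big[1-\prod_k(1-O_k)(1-O'_k)\Big]+\prod_k(1-O_k)(1-O'_k).\tag{4.3}$$

**Step 3: the first part of (4.3).** Expand it into monomials, and resum the factors which carry no multiplier. With $W_{a,\gamma,a'}=A_{a'}^*A_{a'}\mathsf U_\gamma A_a^*A_a$, each remaining factor becomes the column $\mathsf C$ of all the $W$, their row $\mathsf R$, or a single $W$. These are bounded, by unitarity on the cover. Lemma 3.3 gives
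$$\|W\|\lesssim N^{-1/2},\qquad\|Y\mathsf C\|+\|\mathsf RY^*\|\lesssim N^{-1/2}\|Y\|_2\quad\text{for every }Y.$$
Any two of these factors are separated by a power of $\mathsf U$, and so are $D$ and $D'^*$ from them. Read the product in order of time, from right to left. There are four cases.

- If a single $W$ occurs, we gain $N^{-1/2}$.
- If a column is followed by a row, factor the $A_a$ out of the row. This gives $\|\mathsf R\mathsf U^j\mathsf C\|\lesssim\max_a\|A_a\mathsf U^j\mathsf C\|\lesssim(T\ell^{d-1})^{1/2}$.
- Otherwise, if there is a column, the last of these factors is a column. The thinness of $D$ gains $\ell^{1/8}$.
- If there are only rows, the thinness of $D'$ gains $\ell^{1/8}$.

The total is $\prec\mathcal N^MT^3\ell^{1/8}$.

**Step 4: the second part of (4.3).** For every letter write
$$1=o_io_i'+o_i(1-o_i')+(1-o_i)o_i'+(1-o_i)(1-o_i').$$
The second part of (4.3) is the sum of those products in which no principal factor has $o_i$ at all its letters, or $o_i'$ at all its letters. Expand the two middle terms. Each letter then carries $o_i$ (*row*), $o_i'$ (*column*), $o_io'_i$ (*fixed*) or $(1-o_i)(1-o_i')$ (*unmarked*). Every principal factor contains a fixed or unmarked letter, or else both a row letter and a column letter.

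The only backward propagation in $F$ is the possible factor $G_n^*$ in $D'^*$. Split it into sheets, and localize both ends to balls of radius $\ell$. This gives $h^{-C}$ pieces, with $C$ independent of $R$, each following one geodesic of length $O(u)$. Fix one piece.

By Lemma 3.1, the operator $\mathsf U_{\mathbf a}$, smoothly cut off to $|\omega|\le K$, increases $\nu(P)$ by at least $9c_0$ for each tube $P$ of each $a_i$. This holds up to $O(h^\infty)$, since the amplitude gains $\sigma^{-1}$ per derivative along $\mu_P$. By (M3), the other forward factors do not decrease $\nu(P)$.

By (M2), an unmarked letter therefore contributes only if the backward geodesic spends a time $\gtrsim1$ near one of its tubes. During one passage it must then stay there for a time $\gtrsim1/u$, so the cell lies within $Cu\ell$ of that geodesic or of its reverse. This leaves $|\log h|^C$ cells. We sum over them, and from now on treat unmarked letters as fixed.

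Apply Schur's test to the block matrix, using (iii). Assign the weight $J(a_{i-1})$ to the sum over rows if $a_i$ is a row letter, and to the sum over columns otherwise. Sum the letters from last to first. By (i), each summed letter contributes $O(1)$. By (ii), it contributes $O(h^{c\beta})$ if the next letter has a different type. A fixed letter contributes $h^{c\beta}$ as well. So every principal factor, except possibly the first, gives a gain. The total is at most $\mathcal N^Mh^{-C+c\beta(R-1)/2}$.

Choose $R$ so that this exponent exceeds $1$. Then choose $\beta_2$ so that $\mathcal N^MT^3\le\ell^{-1/100}$. This proves (4.2).

In the last statement, the second tensor factor is a bounded forward propagator, and $\|D(Y\otimes Y')\|\lesssim\max_a\|D_aY\|\|Y'\|$. The same proof applies, expanding only the first tensor factor. ∎

We fix $\beta_2$ so that the proposition holds for $u=0$ and for $u=t(0)+1$.

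## 5. The covariance of the noise in a spectral window

### 5.1. Definitions

Let $H,q_1,\dots,q_K$ be real symmetric operators on a space $\mathcal H\subset L^2(X)$ of dimension $O(h^{-d})$. For $z=E+i\eta$ put
$$n=N\eta,\quad S=|H-z|^{-1/2},\quad w=\eta S^2,\quad J_\zeta=S^{-1}G(\zeta)S^{-1},\quad k_j=\sqrt\eta\,S(q_j-b_j)S.$$
The real numbers $b_j=b_j(z)$ are chosen so that $\operatorname{Tr}(wk_j)=0$. The operator $J_z$ is unitary, $\operatorname{Im}J_z=w$, and $\|w\|_2^2=\eta\operatorname{Tr}\operatorname{Im}G(z)$. Define
$$\mathcal K(Y)=\sum_jk_jYk_j,\qquad\mathcal K_0(Y)=\mathcal K(Y)-\frac{\operatorname{Tr}(wY)}nw,\qquad\mathcal G=\Big(\frac{\operatorname{Tr}k_ik_j}n\Big)_{i,j}.$$
Norms of $\mathcal K$ and $\mathcal K_0$ refer to their action on Hilbert–Schmidt operators. We identify $\mathcal K$ with $\sum k_j\otimes k_j$, so that $\|\mathcal G\|_2=\|\mathcal K\|_2/n$.

Let $\mathsf c:\mathcal H\to\mathcal H\otimes\mathbb C^K$ be the column $(k_j)$, and let $\mathsf r=\mathsf c^*$. In a product, each such letter acts on its own copy of $\mathbb C^K$, unless we say otherwise. Thus the *crossing* $\mathsf rY\mathsf c$ is the block matrix with entry $k_jYk_i$ in row $i$ and column $j$.

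View $\mathcal K$ as a tensor with four legs, the two copies of $k_j$ occupying the pairs $(12)$ and $(34)$. Let $\mathsf d_1$ be its distance to the span of the tensors having a factor $w$ on some pair of legs. Let $\mathsf d_2$ be its distance to the span of $w_{13}w_{24}$, $w_{14}w_{23}$, and the tensors having a factor $w$ on $(12)$ or $(34)$. Thus $\mathsf d_2$ measures how far the noise is from a GOE matrix plus a scalar.

Put $\ell'=\ell^{1/3}$. Let $v$ range over the projections to $\mathcal H$ of the $v_x$, for the given $\chi$ and for the Dirac mass.

**Definition 5.1.** The system is *good at $z$*, with accuracy $\delta$ and radius $r$, if the following hold for all $|\zeta-z|\le r\eta$.

- **(P1)** $\|\sum k_j^2\|+|b|\prec1$, $\ \operatorname{Tr}(w+\sum k_j^2)\prec n$, and $\|Sv\|^2\prec N$.
- **(P2)** $\|\mathcal K(J_\zeta)-iw\|+\|\mathsf rJ_\zeta\mathsf c\|\prec\delta$.
- **(P3)** $|N^{-1}\operatorname{Tr}\operatorname{Im}G(\zeta)-1|\prec\delta^{1/4}$, and $|N^{-1}\operatorname{Im}\langle v,G(\zeta)v\rangle-\mathsf v(\chi)/\mathrm{Vol}\,X|\prec\delta^{1/15}$.
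- **(P4)** $\|\mathcal K_0\|\prec\delta^{1/5}$.
- **(P5)** $\mathsf d_1\prec n\ell'$ and $\mathsf d_2\prec n\ell'+(n\ell')^{1/2}$.

A tensor is *traceless* if all its contractions with $w$ vanish. We can write
$$\mathcal K=B+\sum_{\text{pairs }p}w_p\otimes B_p+(\text{multiples of the three tensors }w\otimes w),\tag{5.1}$$
with $B$ and the $B_p$ traceless and $\|B\|=\mathsf d_1$. The summands are orthogonal up to a relative error $O(1/n)$. The contractions of $\mathcal K$ with $w$ are $0$ and $\mathcal K(w)$. Hence all summands other than $B$ have norm $\prec1$, and a good system satisfies
$$\|\mathcal G\|\prec\ell'+1/n.\tag{5.2}$$

If we start from any other choice of $b$, centring replaces $k_j$ by $k_j-\xi_jw$ with $|\xi|\lesssim\|\mathcal G\|^{1/2}$. This changes the operator norms above by $O_\prec(|\xi|)$, and does not change $\mathsf d_1$ or $\mathsf d_2$. Likewise, (P1) and (P3) give
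$$|b(E+2iy)-b(E+iy)|\prec\sqrt y.\tag{5.3}$$

### 5.2. The initial estimates

Return to the operator $H$ of Section 3, and compress everything to $\mathcal H=\operatorname{Ran}\mathbf 1_{H\le1/h}$. In the rest of this section we take $b=0$.

**Proposition 5.2.** *Let $z$ and $\zeta$ be in the range of (4.1). Then (P1) and (P5) hold, and $\|\mathcal G\|\prec\ell/\eta$. Both errors in (P3) are $\prec T\ell^{1/20}$, and the left side of (P2) is $\prec\sqrt\eta$. The bound on (P2) also holds, for the same $H$, if the $q_j$ are replaced by a family built at the scale $\ell'$.*

*Proof.* We use the elementary inequality
$$|H-E-i\eta|^{-1}\lesssim|H-E-iy_0|^{-1}+\sum_{y=2^k\eta\le y_0}\operatorname{Im}G(E+iy).\tag{5.4}$$
Let $B,B'$ denote balls of radius $C\ell$. By (3.1), the operator $\ell^{-1/2}\mathbf 1_B$ is thin of duration $0$. So is $N^{-1/2}$ times evaluation at a point, composed with a fixed frequency cut-off. In (4.1), use (3.1) for $n=O(|\log h|)$ and Proposition 4.2 for larger $n$. With (5.4) for $y_0=1$, we get
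$$\|\mathbf 1_BS\|^2\prec\ell,\qquad\|Sv\|^2\prec N,\qquad\|DS\|\prec1,\tag{5.5}$$
the last one for every thin $D$ of duration $t(0)+1$ with $\|D\|\prec1$. In (P3), the terms $n\ge1$ are bounded by Lemma 4.1 and Proposition 4.2. The term $n=0$ gives the main term, by the local Weyl law.

Let $\mathcal C(Y)=\sum q_jYq_j$ and $\mathcal T(Y)=(q_jYq_i)_{i,j}$. Since $\sum q_j^2\lesssim\ell^{-1}$,
$$\|\mathcal C(Y)\|+\|\mathcal T(Y)\|\lesssim\ell^{-1}\sup_{B,B'}\|\mathbf 1_BY\mathbf 1_{B'}\|.\tag{5.6}$$
Hence $\sum k_j^2\prec w$, which gives (P1). For a unit vector $\xi$ we have $\|\sum\xi_jq_j\|_{L^2}^2\lesssim\ell^{d-1}$. Using $S^2\le1/\eta$ and $S^2(x,x)\prec N$, we get $\|\mathcal G\|\prec\ell/\eta$. Since $\operatorname{Tr}\mathcal G\prec1$, (P5) follows.

For (P2), expand $G(\zeta)$ by (4.1). By (5.6) and Proposition 4.2, the truncation to $\mathcal H$ and the terms with $n>t(0)+1$ are negligible.

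For $1\le n\le t(0)+1$, Lemma 4.1 gives $\|\mathcal C(G_n)\|_2^2\prec\ell^{d-2}N$. This kernel lives within $C\ell$ of the diagonal, so (3.1) gives $\|\mathcal C(G_n)\Xi\|_2^2\prec T\ell^{d-1}N$. Thus $\mathcal C(G_n)$ is thin and bounded. Next,
$$\|\mathcal T(G_n)S\|\lesssim\max_B\|D_BS\|,\qquad\text{where }D_B\text{ is the column }(\ell^{-1/2}\mathbf 1_BG_nq_i)_i.$$
By (3.1) and (5.6), $D_B$ is bounded and $\|D_B\Xi\|_2^2\lesssim T\ell^{d-1}N$. So (5.5) bounds the contribution of these terms by $O_\prec(\eta\|S\|)=O_\prec(\sqrt\eta)$.

For $n=0$, both $\mathcal C(G_0)$ and $D_B$ have norm $\prec1$, and $\|(1-\Xi)S\|\lesssim1$. Egorov's theorem and (2.1) give
$$\mathcal C(G_0)\Xi=i\int_0^\infty\ell^{-1}\phi(t/\ell)e^{it(\zeta-H)}dt\;\Xi+O(\ell)=i\Xi+O(\ell T).$$
Egorov's theorem also gives $D_B\Xi=D_BA\Xi+O(h^\infty)$, where $A$ is a cut-off to the trajectories which reach $B$ in time at most $1$. By Gårding's inequality, $A^*A\lesssim\ell^{-1}\int_{-2}^2U_t^*\mathbf 1_{B'}U_t\,dt+O(h^{1/2})$ for a slightly larger ball $B'$. So $\|A\Xi S\|\prec1$, and (P2) follows. The argument at the scale $\ell'$ is identical. ∎

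### 5.3. A spectral gap

**Proposition 5.3.** *Let $|E|\le1$, $\eta\asymp T^{-1/4}$ and $\kappa=|\log h|^{-3}$. Then $\|\mathcal K_0\|\le1-\kappa$ with overwhelming probability.*

*Proof.* **Step 1: reduction.** We have $\mathcal K\ge0$, because $\mathcal C(x,y)\ge0$. The operator $\mathcal K(w)-w$ has norm $\prec\eta^{1/2}$ and trace norm $\prec n$. So $w$ is an eigenvector with eigenvalue $1$, up to a relative error $\prec\eta^{1/4}$.

Let $\Pi=\mathbf 1_{|H-E|\le\eta^{3/4}}$. Since $\sum k_j^2\prec w$, the form of $\mathcal K$ is $\prec\eta^{1/8}$ on operators killed by $\Pi$ on either side. It therefore suffices to exclude the existence of $Y_0=\Pi Y_0\Pi$ with
$$\|Y_0\|_2=1,\qquad Y_0\perp w,\qquad\langle Y_0,\mathcal KY_0\rangle\ge1-2\kappa.$$
Suppose that it exists, and put $Y=\sqrt\eta SY_0S$. Then
$$\operatorname{Tr}Y=0,\qquad\|Y\|_2^2\le\eta^{-1},\qquad\|(H-E)Y\|_2+\|Y(H-E)\|_2\lesssim\eta^{3/8}.$$

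Let $\mathcal C'$ and $\mathcal K'$ correspond to the scale $\ell'$. By Proposition 5.2, $\Pi\mathcal K'(w\Pi)\Pi\le(1+\eta^{1/5})w\Pi$. The compression of $\mathcal K'$ to $\Pi$ is self-adjoint and preserves positivity, so its norm is at most $1+\eta^{1/5}$. Hence, for bounded $t$ and $s$, the kernel of $Y_{t,s}=U_tYU_s^*$ satisfies
$$\iint\mathcal C|Y_{t,s}|^2\ge1-3\kappa,\qquad\iint\mathcal C'|Y_{t,s}|^2\le1+\kappa.\tag{5.7}$$

**Step 2: an empty annulus.** We use the calculus on $X\times X$, arranged so that $Y\mapsto Y_{t,s}$ quantizes $(\Phi^t,\Phi^s)$. Average (5.7) against a bump function $m(t,s)\ge0$. By Egorov's theorem, this replaces $\mathcal C$ by the symbol
$$\bar{\mathcal C}(\rho,\rho')=\int m(t,s_t)\,\Psi(b_t/\ell)\,dt+O(\ell),\qquad\Psi(b)=\int_{\mathbb R}\phi\big(\sqrt{b^2+s^2}\big)ds.$$
Here $b_t$ is the distance from the base point of $\Phi^t\rho$ to the local geodesic of $\rho'$, attained at time $s_t$. The same formula holds for $\mathcal C'$ with $\ell'$. Since $\Psi$ is nonincreasing, $\bar{\mathcal C}'-\bar{\mathcal C}\ge-C\ell'$. Errors which are powers of $\ell$ are negligible, because $\|Y\|_2^2\le T$.

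Let $d_\perp$ be the distance from $\rho'$ to the local orbit of $\rho$, attained at $\Phi^u\rho$. Take a cut-off $p$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set
$$c_1^+=p(u)\,p(d_\perp^2/\ell^{4/3}),\qquad c_2^+=p(u/10)\,p\big(d_\perp^2/(10\ell^{4/3})\big).$$
Define $c_1^-$ and $c_2^-$ in the same way with the direction of $\rho'$ reversed.

First take $m=1$ on $[-20,20]^2$. Then $\bar{\mathcal C}'\gtrsim1$ on the supports of the $c_2^\pm$. On the annuli where moreover $d_\perp\asymp\ell^{2/3}$, we have $b_t\asymp\ell^{2/3}$ for a set of $t$ of measure $\gtrsim1$, so $\bar{\mathcal C}'-\bar{\mathcal C}\gtrsim1$ there. By (5.7) and Gårding's inequality, $\|\operatorname{Op}(c_2^\pm)Y\|_2\lesssim1$, and the mass of $Y$ on the annuli is $O(\kappa)$.

Next take $m$ supported in $[-\frac14,\frac14]^2$. Geodesics meeting at an angle $\gtrsim\ell^{2/3}$ stay within $C\ell$ for a time $O(\ell')$. Thus $\bar{\mathcal C}\lesssim c_1^++c_1^-+\ell'$. With $Z^\pm=\operatorname{Op}(c_1^\pm)Y$, this gives
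$$|\langle Y,Z^+\rangle|+|\langle Y,Z^-\rangle|\gtrsim1.\tag{5.8}$$

The derivative of $c_1^\pm$ along $(\Phi^t,\Phi^{\pm t})$ is bounded and, up to $O(\ell^{2/3})$, supported on the annuli. Its derivative along each flow separately is $O(c_2^\pm)$. Therefore
$$\|[H,Z^+]\|_2+\|HZ^-+Z^-H-2EZ^-\|_2\lesssim\sqrt\kappa,\qquad\|HZ^\pm\|_2+\|Z^\pm H\|_2\lesssim1.\tag{5.9}$$
In particular, factors $\Xi$ change $Z^\pm$ by $o(1)$. We now show that both terms in (5.8) are $o(1)$, using $\sqrt\kappa|\log h|\to0$.

**Step 3: opposite directions.** For $t=t(0)$, (5.9) gives $(\Xi^mU_t\otimes\Xi^mU_t)Z^-=e^{-2itE}Z^-+o(1)$. Let $D_a$ be the indicator function of the $C\ell^{2/3}$-neighbourhood of a geodesic segment of length $20$ through $a$. These operators are thin. With $D$ as in Proposition 4.2, we have $Z^-=D^*DZ^-+O(h^\infty)$. That proposition gives $\|Z^-\|_2=o(1)$. Since $\operatorname{Op}(c_2^-)Y$ is bounded, $\langle Y,Z^-\rangle=o(1)$.

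**Step 4: equal directions.** The kernel of $Z=Z^+$ lives within distance $3$ of the diagonal. So it lifts to a $\Gamma$-invariant operator $\tilde Z$. We measure such operators by the $L^2$ norm of their kernel on $(\tilde X\times\tilde X)/\Gamma$. By (5.9), $\tilde Z$ commutes with $\tilde\Xi\tilde U_t$ up to $o(1)$ for $T_0\le t\le A|\log h|$.

Apply (3.2) to the columns of $\tilde Z$ and of its transpose. Up to $o(1)$, the kernels of $\tilde\Xi\tilde U_t\tilde Z$ and $\tilde Z\tilde\Xi\tilde U_t$ are
$$\mathsf e(x,y)F(\rho,r-t)\quad\text{and}\quad\mathsf e(x,y)F'(\Phi^r\rho,r-t).$$
Here $r=\mathrm{dist}(x,y)$, and $\rho\in S^*X$ is the direction from $x$ to $y$. The functions $F$ and $F'$ do not depend on $t$, and $F$ has Lipschitz constant at most $h^{-C}$. The measure $|\mathsf e|^2dx\,dy$ is the Liouville measure times $dr$. Comparing two values of $t$, we get $\|F\circ\Phi^t-F\|_{L^2}=o(1)$ for $0\le t\le A|\log h|$, for any fixed $A$.

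Hopf's argument gives, with $\bar F$ the mean over $\rho$,
$$\|F-\bar F\|\lesssim\sup_{0\le t\le t_1}\|F\circ\Phi^t-F\|+e^{-ct_1}\operatorname{Lip}F.$$
To see this, move a random point uniformly along its local unstable leaf, then along its local stable leaf, then along the flow. Each increment of $F$ is bounded in $L^2$ by the right side, since $F\circ\Phi^{\mp t_1}$ is almost constant on the leaves. The holonomies have Jacobians bounded above and below [Br], uniformly under Hypothesis 2.1. So each intermediate point has bounded density, and the first and last points have a joint density bounded below near the diagonal. The inequality follows by connectedness.

Thus $F=\bar F(r-t)+o(1)$. One more factor $\tilde\Xi$ mollifies $\bar F$ into a symbol. Lemma 3.1(2) then gives $Z=f(H)+o(1)$, where $\hat f$ is supported in $[-5,5]$ and $\|f'\|_\infty\lesssim N^{-1/2}$. Both $Z$ and $f(H)$ are microlocalized where $c_2^+=1$. Since $\operatorname{Tr}Y=0$,
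$$|\langle Y,Z\rangle|\le|\langle Y,f(H)-f(E)\rangle|+o(1)\lesssim N^{-1/2}\|\Pi\|_2\|(H-E)Y\|_2+o(1)=o(1).$$
This contradicts (5.8). ∎

## 6. Renormalization

### 6.1. The flow

Let $\delta$ and $\theta$ be positive powers of $h$. The exponent of $\theta$ is chosen last, so small that all factors $\theta^{-C}$ below are harmless. The exponents $C$ may depend on that of $\delta$, but not on $\theta$.

We add a noise of variance $t$ to a given system. Fix $z=E+i\eta$ with $\eta'=\eta-t\ge\theta t$, and put $\vartheta=\eta'/\eta$. We assume (P1) and (P3) at $E+iy$ for $\eta\le y\le h^{-c}\eta$, and $\|\mathcal G\|\prec\delta^{10}$ at $z$. For $0\le s\le1-\vartheta$ set
$$A_s=\sum_jk_jB_j(s),\qquad H_s=H+S^{-1}A_sS^{-1},\qquad R_\zeta=S^{-1}(H_s-\zeta+is\eta)^{-1}S^{-1}.$$
We consider $|\zeta-z|\le\frac34r\eta$ with $\operatorname{Im}\zeta\ge t+\eta'/4$. Then $R_\zeta(0)=J_\zeta$, and Itô's formula gives
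$$dR=-R\,dA\,R+RDR\,ds,\qquad D=\mathcal K(R)-iw.\tag{6.1}$$

Primes refer to the final operator $H_{1-\vartheta}$ at the point $E+i\eta'$, with the old vector $b$. With $\Sigma=S^{-1}S'$,
$$k_j'=\sqrt\vartheta\,\Sigma^*k_j\Sigma,\qquad w'=\vartheta\,\Sigma^*w\Sigma,\qquad\Sigma J'_{\zeta-it}\Sigma^*=R_\zeta.\tag{6.2}$$
Let $\mathcal Z$ be the set of points $z+i(2^k-1)\eta'$ with $k\ge0$ and $2^k\eta'\le r\eta/2$.

**Lemma 6.1.** *We have $|H_s-z|^{-1}\prec S^2\prec|H_s-z|^{-1}$. Consequently $\|R_\zeta\|\prec\theta^{-1}$, $\|\Sigma\|^2\prec\vartheta^{-1}$, and at the final time*
$$\Sigma\Sigma^*\prec1+\sum_{\zeta\in\mathcal Z}\operatorname{Im}R_\zeta.\tag{6.3}$$

*Proof.* Let $a>0$ be small and $S_y=|H-E-iy|^{-1/2}$. By (P1), (5.3) and (2.4), we have $\|S_y(H_s-H)S_y\|\le h^{a/3}$ for $y=h^{-a}\eta$, and hence for all larger $y$. A Neumann series gives $\operatorname{Im}(H_s-E-iy)^{-1}\le2S_y^2$. Summing over dyadic $y$,
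$$|H_s-E-ih^{-a}\eta|^{-1}\lesssim|\log h|\,S_{h^{-a}\eta}^2.$$
This proves the first inequality. It also lets us exchange the roles of $H$ and $H_s$, which proves the second. Finally, (6.3) follows from (5.4). ∎

### 6.2. Crossings remain small

A Grönwall argument would lose a power of $\theta$ in (P2) at every step. The next lemma avoids this.

**Lemma 6.2.** *If (P2) and (P4) hold at $z$, then $\|D\|+\|\mathsf rR\mathsf c\|\prec\delta$ along the flow.*

*Proof.* Fix $\zeta$, and stop the flow when this sum reaches $\delta^{2/3}$.

First let $\mathfrak l=n^{-1}\operatorname{Tr}(wRwR)$. Initially $\mathfrak l=\eta N^{-1}\partial_\zeta\operatorname{Tr}G$, which is $O_\prec(\delta^{1/4})$ by (P3) and the gradient estimate for harmonic functions. By (6.1) and (P4), its drift is $\mathfrak l^2+O(\theta^{-C}\delta^{1/5})$. Its martingale part is $O(\theta^{-C}\|\mathcal G\|^{1/2})$. Hence
$$|\mathfrak l|\le\theta^{-C}\delta^{1/5}.\tag{6.4}$$

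**Words.** A *word* is a product $x_1Rx_2R\cdots Rx_m$ with letters $x_i\in\{\mathsf r,\mathsf c\}$, where $x_1=\mathsf r$ and $x_m=\mathsf c$. A letter $\mathsf r$ may be *matched* with a letter $\mathsf c$ to its right, meaning that they share their copy of $\mathbb C^K$. We require the two end letters to be either both unmatched or matched to each other. A *peak* is a factor $\mathsf rR\mathsf c$. If its two letters are matched to each other, it stands for $D$.

Every word contains a peak, so it is $\prec\delta$ at $s=0$. By (6.1), its two quadratic variations in (2.4) are bounded by the squared norms of words with one more letter. Its drift is a sum of words with one more matched pair. By downward induction on the length, it suffices to show that all words of lengths $m_0$ and $m_0+1$ are $\prec\delta$, for some fixed $m_0$. We take $m_0=10k^3$ with $k$ large.

A word with two peaks has norm at most $\theta^{-C}\delta^{4/3}$. So consider a word $Y$ whose letters are $\mathsf r\cdots\mathsf r\,\mathsf c\cdots\mathsf c$. To bound Hilbert–Schmidt norms, we may replace any unmatched letter, or both letters of a matched pair, by an independent copy of $\sum g_jk_j$, with standard Gaussian $g_j$, and take second moments. These matrices have norm $\prec1$.

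**Case 1: $Y$ has more than $k^2$ matched pairs.** Leave aside a possible central factor $D$. By the Erdős–Szekeres theorem, there are $k$ pairs which are all nested or all mutually crossing. Take such a family of maximal size, and replace all other letters by Gaussian matrices. In both cases $Y$ is obtained, by contraction with matrices of norm at most $\theta^{-C}$, from an operator
$$\mathcal K(Y_1\otimes Y_1')\,\mathcal K\,(Y_2\otimes Y_2')\cdots\mathcal K$$
with at least $k$ factors $\mathcal K$. Here $Y_i$ and $Y_i'$ are the two segments between consecutive selected pairs, transposed if necessary. By (P4),
$$\|\mathcal K(Y_i\otimes Y_i')\mathcal K\|\lesssim\theta^{-C}\delta^{1/5}+n^{-1}|\operatorname{Tr}(wY_iwY_i'^{\mathsf T})|.$$

If the two segments contain no letter, the last term is bounded by (6.4). Otherwise, by maximality, they contain no complete matched pair. So some Gaussian matrix occurs in them exactly once, and the last term is $\prec\theta^{-C}\|\mathcal G\|^{1/2}$. Therefore $\|Y\|_2\le h^{-C_d}\theta^{-C}\delta^{(k-1)/10}$, with $C_d$ depending only on $d$. This is at most $\delta$ for large $k$.

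**Case 2: $Y$ has at most $k^2$ matched pairs.** Then it has a run of $k$ consecutive unmatched letters of the same kind. By transposition we may assume that they are $\mathsf c$'s. Take the rightmost $\mathsf r$ which is not matched with a letter to the left of this run. It exists, by the condition on the end letters. Then
$$\|Y\|\le\theta^{-C}\|\mathsf rY_1(R\mathsf c)^k\|,$$
where the segment $Y_1$ needs no copy of $\mathbb C^K$ as input.

Let $\mathcal L(B)=\mathcal K(R^*BR)$. The square of the last norm is the norm of the block matrix $(\mathcal L^k(B_{ij}))_{i,j}$, where $B_{ij}=Y_1^*k_ik_jY_1$. Split each $\mathcal K$ into $\mathcal K_0$ and its rank-one part. The term containing only $\mathcal K_0$ is at most $h^{-C_d}\theta^{-C}\delta^{k/5}$.

Every other term is a matrix of norm at most $\theta^{-C}$, tensored with $(n^{-1}\operatorname{Tr}(Y_2B_{ij}))_{i,j}$ for some $\|Y_2\|\le\theta^{-C}$. This $K\times K$ matrix has norm at most
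$$\theta^{-C}\sup_{|\xi|=1}n^{-1}\Big\|\sum_j\xi_jk_jY_1\Big\|_2^2\le\theta^{-C}\|\mathcal G\|.$$
So again $\|Y\|\le\delta$.

All words are thus $\prec\delta$, and the stopping time is not reached. ∎

### 6.3. Tensor products of resolvents

**Lemma 6.3.** *Assume the conclusion of Lemma 6.2. Let $R_1,R_2,\dots$ be chosen among $1$, $R_\zeta$ and $\overline{R_\zeta}$, with $\zeta\in\mathcal Z$.*

1. *Let $B$ be a fixed tensor, and let $\langle Y,B\rangle$ denote contraction on two of its legs. For every admissible $\zeta$ we have $\|\langle R_\zeta-J_\zeta,B\rangle\|\prec\theta^{-C}\delta^{1/3}\sqrt n\|B\|$.*
2. *The operator $Z_s=|\mathcal K_0|^{1/2}(R_1\otimes R_2)|\mathcal K_0|^{1/2}$ satisfies $\|Z_s\|\le\|\mathcal K_0\|+\theta^{-C}\delta^{1/4}+\int_0^s\|Z\|^2$.*
3. *If (P4) holds and $B,B'$ are fixed traceless tensors with $k\in\{2,4\}$ legs, then $|\langle B',R_1\otimes\dots\otimes R_k\,B\rangle|\prec\|B\|\|B'\|$.*

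*Proof.* (1) The quadratic variation is at most $\theta^{-C}n\|\mathcal G\|\|B\|^2$. By (P1), the trace norm of $D$ is at most $\theta^{-C}n$. So $\|D\|_2^2\le\theta^{-C}\delta n$, which bounds the drift.

(2) Put $\Psi=|\mathcal K_0|^{1/2}$, and note that $\|\Psi Y\|^2\le\|Y\|\|\mathcal K_0Y\|$. We have $\|Z_0\|\le\|\mathcal K_0\|$, because $\|J_\zeta\|\le1$ on $\mathcal Z$.

Each quadratic variation of $Z$ contains a factor $\Psi(R\mathsf c\otimes1)$, up to adjoints, conjugation and exchange of the two legs. The operator $\mathcal K(R\mathsf c\otimes1)$ contains the crossing $\mathsf rR\mathsf c$, so it is $\prec\delta$. The rank-one part of $\mathcal K$ contributes at most $\theta^{-C}\|\mathcal G\|^{1/2}$. Hence the martingale part is at most $\theta^{-C}\delta^{1/2}$. So is the drift due to $D$.

The remaining drift, present when neither factor is $1$, is
$$\Psi(R_1\otimes R_2)\,\mathcal K\,(R_1\otimes R_2)\Psi.$$
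Its $\mathcal K_0$ part has norm at most $\|Z\|^2$. Its rank-one part has norm at most $\theta^{-C}n^{-1/2}\|\mathcal K_0(R_1wR_2)\|_2$.

By (P3) and (1), we have $n^{-1}\operatorname{Tr}(wR_\zeta)=c_1+i+O_\prec(\delta^{1/4})$, where $c_1$ is real and independent of $\zeta$ and $s$. Thus both $\mathcal K_0(R_\zeta)$ and $\mathcal K_0(\overline{R_\zeta})$ equal $-c_1w$, up to $O_\prec(\delta^{1/4}\sqrt n)$ in Hilbert–Schmidt norm. By the resolvent identity, $R_1wR_2$ is a difference quotient of $R_1$ and $R_2$. Using Cauchy's estimate when the two spectral parameters are close, we get $\|\mathcal K_0(R_1wR_2)\|_2\le\theta^{-C}\delta^{1/4}\sqrt n$.

(3) For real unit vectors $u,u'$ we have
$$\sum_j\langle u,k_ju'\rangle^2\le\|\mathcal K_0\|+1/n.\tag{6.5}$$
So the martingale part is negligible. The drifts due to $D$ and to $\mathcal K_0$ are negligible too. There remain terms such as
$$n^{-1}\langle B_1',R_3\otimes R_4\,B_1\rangle,\qquad B_1=\langle R_1wR_2,B\rangle,$$
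with $B_1'$ defined similarly. We claim that, up to a negligible error, $B_1$ is a traceless tensor of norm $O(\sqrt n\|B\|)$ which does not depend on the Brownian motion. The case $k=2$ follows at once from this, and the case $k=4$ then follows from the case $k=2$.

If the two spectral parameters lie in the same half-plane, (1) and Cauchy's estimate show that $B_1$ stays close to its initial value. Otherwise, let $y_i=\operatorname{Im}\zeta_i/\eta\ge1$. By (1), $B_1$ is close to
$$\frac{\langle J_{\zeta_1}-\overline{J_{\zeta_2}},B\rangle}{i(y_1+y_2-2s)}.$$
Now $J_z-\overline{J_z}=2iw$ contracts to zero with $B$, and $\|J_{\zeta_i}-J_z\|_2\lesssim(y_i-1)\sqrt n$. Since $s<1$, the claim follows. ∎

### 6.4. From one scale to the next

**Proposition 6.4.** *Suppose that the system is good, with accuracy $\delta$ and radius $r\le\frac12$, on the domain $|E|\le r$, $t\le\eta\le\bar\eta$. Assume $\ell'+1/(Nt)\lesssim\delta^{10}$ and $h^{-c}t\le\bar\eta\le h^c$. Let $\omega'$ be a new standard Gaussian vector. Then any system*
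$$H^+=H+\sqrt t\sum_j\omega_j'q_j+O(h^{1/3}t),\qquad q_j^+=q_j+O(h^{1/3}\sqrt t)$$
*is good, with accuracy $\delta$ and radius $r/2$, on the domain $|E|\le r/2$, $\theta t\le\eta\le\theta^{1/2}\bar\eta$.*

*Proof.* We first check the five properties for the primed system.

(P2) follows from (6.2), Lemma 6.2 and $\vartheta\|\Sigma\|^2\prec1$.

(P3) follows from Lemma 6.3(1) with $B=w$, and from (6.1) and (6.5) applied to $\langle Sv,RSv\rangle$.

For (P1), (6.3) gives $\|\mathcal K(\Sigma\Sigma^*)\|\prec1$, $\operatorname{Tr}(w\Sigma\Sigma^*)\prec n$ and $\|S'v\|^2\prec N$. For $\zeta\in\mathcal Z$ we have $\operatorname{Im}R=yRwR^*$, where $y=(\operatorname{Im}\zeta-t)/\eta$. Lemma 6.1 gives $yR^*R\prec\Sigma\Sigma^*$, so $\operatorname{Tr}\operatorname{Im}R\prec n$. Using (6.3) twice, $\operatorname{Tr}(\Sigma\Sigma^*\mathcal K(\Sigma\Sigma^*))\prec n$. Now apply (6.2).

For (P4), (6.2) gives $\mathcal K_0'=\vartheta(\Sigma^*)^{\otimes2}\mathcal K_0\Sigma^{\otimes2}$. By (6.3) and Lemma 6.3(2),
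$$\|\mathcal K_0'\|\prec\vartheta\,\frac{\lambda}{1-\lambda},\qquad\lambda=\|\mathcal K_0\|+\theta^{-C}\delta^{1/4}.\tag{6.6}$$

For (P5), Lemma 6.3(3) and (6.3) give $\|(\Sigma^*)^{\otimes k}B\|\prec\|B\|$ for traceless $B$. Apply $\vartheta(\Sigma^*)^{\otimes4}$ to (5.1), and use $w'=\vartheta\Sigma^*w\Sigma$ and $\|w'\|_2^2\asymp\vartheta n$. We obtain
$$\mathsf d_1'\prec\vartheta\,\mathsf d_1,\qquad\mathsf d_2'\prec\vartheta\,\mathsf d_1+\sqrt\vartheta\min(\mathsf d_2,1).$$
Since $\min(\mathsf d_2,1)\prec(n\ell')^{1/2}$, this is (P5).

Recentring costs $\|\mathcal G'\|^{1/2}\le\theta^{-C}\delta^5$. The error terms in $H^+$ and $q_j^+$ change the weight $S'$ by a bounded invertible factor. Apart from this, they change each $J'_\zeta$ and $k_j'$ by $O(h^{1/4})$ in norm, and each $k_j'$ by $O(h^{1/4}\sqrt{n'})$ in Hilbert–Schmidt norm. All of this is harmless, since $K\le h^{-1/100}$.

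Finally, $H+\sqrt t\sum\omega_j'q_j$ is $H_{1-\vartheta}$ plus the scalar $\sqrt t\langle b(z),\omega'\rangle$. This scalar is $o(1)$ and continuous in $E$. By the intermediate value theorem, the shifted points cover the new domain. ∎

To start the induction we must amplify the gap of Proposition 5.3.

**Proposition 6.5.** *There are $0<c_2<c_3$ and $c_4>0$ such that the system of Section 5.2 is good, with accuracy $h^{c_4}$ and radius $\frac12$, on the domain $|E|\le\frac12$, $h^{c_3}\le\eta\le h^{c_2}$.*

*Proof.* By Proposition 5.2, only (P4) is missing. Let $t=T^{-1/4}$ and $\delta=t^{1/2}$. Split off a noise of variance $t$, and run the flow with $b=0$ on the space $\mathcal H$ of the remaining operator.

Each $H_s$ is the compression of an operator of the type studied in Section 5.2. By the Schur complement formula, the compression changes the resolvent by $O(h^{1/2})$. So Proposition 5.2 and Lemma 6.1 give the conclusion of Lemma 6.2 directly.

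Lemma 6.3(2) does not use (P4). Hence (6.6) holds, with $\lambda\le1-\kappa/2$ by Proposition 5.3. Thus $\|\mathcal K_0'\|\prec\theta^{1/2}$ for $\theta t\le\eta'\le\theta^{1/2}t$. Passing to the space $\mathcal H$ of the full operator, and centring, change this by a positive power of $h$. ∎

## 7. The last window

**Proposition 7.1.** *Let $n_0=\delta^{-10}$, and suppose that $n_0^{200}\ell'\le1$. Let the system be good with accuracy $\delta$ on the domain $|E|\le r$, $n_0\le N\eta\le n_0^6$. Put $t=n_0^2/N$. With overwhelming probability, every real $\psi\in\mathcal H$ with*
$$\|\psi\|^2=\mathrm{Vol}\,X,\qquad\Big\|\Big(H+\sqrt t\sum_j\omega_j'q_j\Big)\psi\Big\|\le h^{1/4}t$$
*satisfies (2.3) and $\|\psi\|_\infty\prec n_0$.*

*Proof.* By the intermediate value theorem and a net, we may fix $z=E+it$ and consider quasimodes of $H-E+Q$, where $Q=\sqrt t\sum\omega_j'(q_j-b_j)$. Put $A=SQS$ and $u=t^{-1/2}S^{-1}\psi$. Then
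$$(\operatorname{Re}J_z+A)u=O(h^{1/4}).$$
The proof of Lemma 6.1 gives $\|(J_z^{-1}+A)^{-1}\|\prec1$. So $\|u\|\prec1$, and (P1) gives $\|\psi\|_\infty\prec\sqrt{Nt}=n_0$.

**Step 1: the noise is GOE on a large window.** Let $\Lambda=n_0^3$ and $W=\mathbf 1_{|H-E|\le\Lambda t}$. Integrating (P3) at the height $n_0/N$, we see that an interval $I$ in this window contains
$$\tfrac N\pi|I|\big(1+O_\prec(\delta^{1/4})\big)+O_\prec(n_0)\tag{7.1}$$
eigenvalues. The analogous formula holds for $\langle v,\mathbf 1_I(H)v\rangle$.

By (P5), $\mathsf d_2\prec n_0^{-99}$. So, modulo scalars, the covariance of $WQW$ is extremely close to that of a GOE matrix $\mathsf G$ with off-diagonal variance $at/N$. Testing (5.1) against $w_{13}w_{24}$ and using (P4) gives $a=1+o(1)$. We can therefore couple the two Gaussian matrices so that
$$WQW=\mathsf G+stW+O_\prec(n_0^{-10}t),$$
with a Gaussian scalar $s$. The variance of $\operatorname{Tr}(wWAW)$ is $O(n^2\|\mathcal G\|)$, and that of $\operatorname{Tr}(wS\mathsf GS)$ is $O(1)$. So (5.2) gives $|s|\prec n_0^{-1}$.

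**Step 2: removing the other levels.** Let $W'=1-W$. By (P1) at the height $\Lambda t$ and (5.3), $\|W'AW'\|\prec\Lambda^{-1/2}$. Also $\|W'\psi\|\prec\Lambda^{-1/2}$. On the range of $W'$, the operator $\operatorname{Re}J_z$ is its own inverse up to $O(\Lambda^{-2})$. Solving for $W'u$, we find
$$\big(W(\operatorname{Re}J_z+A)W-\mathcal E\big)u=O_\prec(\Lambda^{-1/2}),\qquad\mathcal E=WAW'(\operatorname{Re}J_z)W'AW.$$

By Wick's formula and (P5),
$$\mathbb E\|\mathcal E-\mathbb E\mathcal E\|_2^2\le2\|W'\mathcal K(W)W'\|_2^2\prec\|wW'\|_2^2+n_0^{-1}\prec n_0^{-1}.$$
By Step 1,
$$\mathbb E\mathcal E=W\mathcal K(\operatorname{Re}J_z)W-aN^{-1}\operatorname{Tr}(W\operatorname{Re}G(z))\,wW+O_\prec(\delta).$$
The first term is $\prec\delta$ by (P2). The second is $\prec\delta^{1/4}$ by (7.1), because $\operatorname{Re}G(z)$ is odd about $E$. Hypercontractivity now gives $\|\mathcal E\|\prec\delta^{1/4}$.

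Put $\mu=\delta^{1/15}$. Cut the window into intervals of length $\asymp\mu^3t$, with spectral projections $P_i$. Replace $WH$ by an operator $\hat H$ which is constant on each of them, and let $M=\hat H+\mathsf G$. We have shown that
$$\|S(M-E)W\psi\|\prec\mu^3\sqrt t.$$
As in Lemma 6.1, $|M-z|^{-1}\prec S^2$. So $\psi$ is within $O_\prec(\mu)$ of the space $\mathcal V=\operatorname{Ran}\mathbf 1_{|M-E|\le\mu^2t}$.

**Step 3: $\mathcal V$ is small and spread out.** Let $\zeta=E+i\mu^2t$ and $m=N^{-1}\operatorname{Tr}(M-\zeta)^{-1}$. Gaussian concentration gives $|m-\mathbb Em|\prec\mu^{-4}n_0^{-1/2}$. We also have $\|(M-\zeta)^{-1}\|_2^2\prec\mu^{-4}N/t$. So Gaussian integration by parts gives
$$\mathbb Em=N^{-1}\operatorname{Tr}(\hat H-\zeta-at\,\mathbb Em)^{-1}+O_\prec(\mu^{-7}n_0^{-1/2}).$$
By (7.1), the right side is $O(|\log h|)$. So the point $\zeta+at\mathbb Em$ is well inside the window, and (7.1) then gives $\operatorname{Im}m\asymp1$. Hence $\dim\mathcal V\lesssim\mu^2n$.

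Deleting the block $P_i$, of rank $\asymp\mu^3n$, changes $m$ by $O(\mu)$. So the resolvent $G^{(i)}$ of the minor satisfies $\operatorname{Tr}\operatorname{Im}G^{(i)}\asymp N$. Its norm times the rank of $P_i$ is $O(\mu N)$. Gaussian concentration and a net give $P_i\mathsf G(\operatorname{Im}G^{(i)})\mathsf GP_i\gtrsim tP_i$. By the Schur complement formula, $\|P_i(M-\zeta)^{-1}P_i\|\lesssim1/t$. Thus
$$\|P_if\|^2\lesssim\mu^2\|f\|^2\qquad\text{for all }f\in\mathcal V\text{ and all }i.\tag{7.2}$$

**Step 4: rotations.** Let $O$ be block diagonal, with independent Haar orthogonal blocks on the ranges of the $P_i$. Then $OMO^{\mathsf T}$ has the law of $M$. So it suffices to prove (2.3) for all normalized vectors of $O\mathcal V$, with $M$ fixed as in Step 3.

By Schur's test, the functional $f\mapsto\int_{\mathcal U}e^{i\langle f,v_x\rangle}dx$ is Lipschitz on $L^2$, uniformly in $h$. Fix a normalized $f\in\mathcal V$. The vectors $P_iOf$ are independent and uniform on spheres. So $Of$ is within $o(1)$, in mean square, of a Gaussian vector with covariance $\sum_i\|P_if\|^2P_i/\operatorname{Tr}P_i$. By (7.1) and its analogue, the pairing of this vector with $v_x$ has variance $\mathsf v(\chi)+o(1)$. The mean of the functional therefore has the required limit.

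By concentration on products of spheres [Le] and (7.2), the probability of a deviation $\varepsilon/4$ is at most $Ce^{-c\varepsilon^2\mu n}$. A sufficiently fine net of the sphere of $\mathcal V$ has $e^{C_\varepsilon\mu^2n}$ points. A union bound concludes, as in Milman's proof of Dvoretzky's theorem. ∎

## 8. Proof of the main results

### 8.1. The semiclassical statements

*Proof of Theorem 2.4.* Choose the exponent of $\delta$ so small that $\delta\ge h^{c_4}$, that $n_0=\delta^{-10}\le h^{-\varepsilon/2}$, and that $n_0^{200}\ell'\le1$. Choose $\theta$ as in Section 6, in such a way that $t_m=\theta^mh^{c_3}$ equals $n_0/N$ for some fixed integer $m=m_*$. Write
$$\sigma\omega=\sigma_0\omega^\flat+\sum_{0\le m<m_*}\sqrt{t_m}\,\omega^{(m)}+\sqrt{n_0^2/N}\,\omega',$$
with independent standard Gaussian vectors. Then $\sigma_0\sim\sigma$.

Let $H^\flat$ be the operator with noise $\sigma_0\omega^\flat$ and no remainder, and let $\mathcal H$ be its space from Section 5.2. At each partial sum, consider the compressions to $\mathcal H$ of $H_\omega$ and of the operators $\sigma^{-1}\partial_{\omega_j}H_\omega$. The first of these systems differs by $O(h^{1/2})$ from that of Proposition 6.5, so it is good.

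By Taylor's formula and Hypothesis 2.2, consecutive systems are related as in Proposition 6.4. At each step the bottom of the domain decreases by $\theta$, and the top only by $\theta^{1/2}$. After $m_*$ steps, the hypotheses of Proposition 7.1 hold.

Let $\psi$ be as in the theorem. The operator $H_\omega$ is elliptic away from $S^*X$, so the component of $\psi$ orthogonal to $\mathcal H$ is $O(h^{2d^2})$. Its component in $\mathcal H$ is then a quasimode to which Proposition 7.1 applies. All constants depend only on those in the hypotheses. ∎

If $\psi$ has Lipschitz constant $O(h^{-d-1})$, as eigenfunctions do, the last conclusion of Theorem 2.4 implies
$$\|\psi\|_\infty\le3h^{-\varepsilon}.\tag{8.1}$$
Otherwise $|\psi|\ge2h^{-\varepsilon}$ on a ball of radius $h^{d+1}$, which contradicts the $L^2$ approximation.

*Proof of Corollary 2.5.* For a fixed $E$, use the semiclassical parameter $h/\sqrt{2E}$. We obtain (2.2) with $\mathcal R_\omega=0$ and $\sigma\asymp h^{\alpha-1+\beta/2}$. Take a union bound over a net of values of $E$ with mesh $h^{2d^2+2}$, and use (8.1). ∎

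### 8.2. Almost every metric

*Proof of Theorem 2.3.* Choose a decreasing sequence of values of $h$ such that every large number is within $h^{2d^2+1}$ of one of the $1/h$, and such that $\sum h^{2d^2+3}<\infty$. Fix $k_0\ge10$ with $\beta_0(k_0-2)\ge2d^2+3$. Fix also a countable dense list of data $(\mathcal U,\text{frame},\chi)$, where frames are transported between conformal metrics by scaling.

**Step 1: extracting a noise.** Let $m$ be large. Let $\mathcal E_m$ be the event that $\|\varphi\|_{C^{k_0}}\le m$ and that the curvature of $g$ is at most $-1/m$. Put $\ell=h^{\beta_0/m}$ and $\sigma=1/\ell$, and let $\mathsf P$ be the projection on the $e_k$ with $\lambda_k\le\ell^{-2}$. Suppose that
$$c_k\ge h^{1/2}\qquad\text{whenever }\lambda_k\le\ell^{-2}.\tag{8.2}$$
Then $\varphi=\varphi'+\varphi''$ with independent Gaussian summands, where $\varphi''$ has covariance $h\mathsf P$.

Given $\varphi'$ with $\|\varphi'\|_{C^{k_0}}\le m+1$, define the $q_j$ using $\kappa_j=e^{\varphi'(x_j)}$. They satisfy $\mathsf Pq_j=q_j+O(h^\infty)$. The covariance of
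$$\varphi_1=-h\sigma\sum_j\omega_j\mathsf Pq_j$$
is at most $h\mathsf P$. So we can write $\varphi=\varphi_0+\varphi_1$, where $\omega$ is standard Gaussian conditionally on $(\varphi',\varphi_0)$. For large $m$, both $\varphi''$ and $\varphi_1$ are $O(h^{1/4})$ in $C^{k_0}$ with overwhelming probability.

Let $\bar\varphi$ be $\varphi_0$ smoothly truncated at the frequency $h^{-\beta_0}$. On $\mathcal E_m$, the metric $\bar g=e^{2\bar\varphi}g_0$ and the $q_j$ satisfy Hypotheses 2.1 and 2.2, with constants depending only on $m$. Moreover $\|\bar\varphi-\varphi_0\|_{C^2}=O(h^{2d^2+3})$.

Let $\psi$ be an eigenfunction of $g$ whose frequency is within $h^{2d^2+1}$ of $1/h$, and put $f=e^{(d-2)\varphi_1/2}$. By the conformal change formula, $f\psi$ is an $O(h^{2d^2+1})$ quasimode of
$$\frac1{2h}(-h^2\Delta_{\bar g}-1)+\frac{1-e^{2\varphi_1}}{2h}+\frac h2\,\frac{\Delta_{\bar g}f}f.$$
This is an operator of the form (2.2) with an admissible remainder. Passing between $(f\psi,\bar g)$ and $(\psi,g)$ changes the left side of (2.3) by $o(1)$.

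Theorem 2.4 and (8.1) now give $h_m>0$, independent of $(c_k)$, with the following property. Let $h\le h_m$ and assume (8.2). On $\mathcal E_m$, outside an event of probability $h^{2d^2+3}$, all such $\psi$ satisfy $\|\psi\|_\infty\le h^{-1/m}$, and they satisfy (2.3) with $\varepsilon=1/m$ for the first $m$ data.

**Step 2: a diagonal argument.** We may assume that $h_m$ is decreasing and that $h_m\le e^{-m^2}$. Choose $s(\lambda)\to\infty$ with $s(\lambda)\le m$ for $\lambda\le1/h_{m+1}$. If $h_{m+1}<h\le h_m$ and $\lambda_k\le\ell^{-2}$, then
$$c_k\ge c\,2^{-m}h^{2\beta_0}\ge h^{1/2}$$
for large $m$. So (8.2) holds in this range of $h$.

The events $\mathcal E_m$ increase to the event that $g$ is negatively curved. By the Borel–Cantelli lemma, almost surely on that event, every sequence of eigenfunctions satisfies the sup-norm bound, and the left side of (2.3) tends to zero for each datum in the list. By Schur's test this extends to all data.

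Thus the characteristic functionals of the rescaled eigenfunctions converge to that of the Berry Gaussian field. Their laws are tight in $C^\infty(\mathbb R^d)$, by elliptic estimates and Markov's inequality, as in [In, Lemma 1]. This proves the convergence in law. ∎
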